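\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\OO}{\mathrm{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Splay Trees with Many Fingers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{$k$-finger bound} of an access sequence is the least cost of serving it with $k$ pointers that move in one fixed search tree. An offline binary search tree can match this bound to within a factor of $\OO(\log k)$, which is best possible. Whether splay trees or the Greedy algorithm can do the same has been open. We prove that both can, for every $k\geq\log^* n$, where $n$ is the number of keys. The threshold $\log^* n$ can be replaced by any fixed level of the inverse Ackermann hierarchy. For smaller $k$, including constant $k$, we prove the same bound with an extra factor of $2^{\OO(\alpha(n))}$. The best previous bounds for $k\geq 2$ had an extra factor of $\log\log n$ or more. Our analysis adapts the node groups that Tarjan and Xu devised for pairing heaps.
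\end{abstract}

\section{Introduction}\label{S:intro}

A \emph{binary search tree} on the keys $1,\dots,n$ serves a sequence $X=x_1,\dots,x_m$ of \emph{accesses}. Each access starts at the root, and the tree can be changed by rotations. Two online algorithms are conjectured to be within a constant factor of the best offline algorithm on every sequence: the \emph{splay tree}~\cite{ST85} and \emph{Greedy}~\cite{DHIKP09}. One way to test this conjecture is to compare them with other ways of exploiting locality. A \emph{$k$-finger strategy} does no rotations. Instead, knowing $X$ in advance, it does the following:

\begin{itemize}
\item[] It chooses a fixed binary search tree on the keys, the \emph{reference tree}.
\item[] It places $k$ pointers, the \emph{fingers}, on nodes of this tree.
\item[] It serves each access by moving one finger along tree edges to the accessed key.
\end{itemize}

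If the fingers traverse $D$ edges in all, the cost of the strategy is $m+D$. The \emph{$k$-finger bound} $F_k(X)$ is the least cost of a $k$-finger strategy for $X$. Demaine et al.~\cite{DILO13} showed that an offline binary search tree can simulate $k$ fingers with a slowdown of $\OO(k)$. Chalermsook et al.~\cite{CGKMS18} reduced the slowdown to $\OO(\log k)$. This is optimal, since sequences that use only $k$ keys have $F_k(X)=m$ and can require $\Omega(m\log k)$ time~\cite{Wilber89}. We say an algorithm has the \emph{$k$-finger property} if its cost from any initial tree is $\OO((F_k(X)+n)\log(k+1))$. The term in $n$ pays for the initial tree.

Chalermsook et al.\ also gave an online algorithm, based on multiplicative weights, whose slowdown is $(\log k)^{\OO(1)}$. They asked whether splay trees or Greedy match the $k$-finger bound. For one finger, Iacono and Langerman~\cite{IL16} had shown that Greedy does, and Cole et al.~\cite{CMSS00,Cole00} had shown that splay trees meet the weaker dynamic finger bound. For $k\geq 2$, the best results on these two algorithms come from their recently proved competitive ratios. These give the $k$-finger property with an extra factor of $\OO(\log\log n\cdot(\log\log\log n)^2)$ for splay trees~\cite{Splay26} and $\OO(\log\log n)$ for Greedy~\cite{Lewenstein26}, the latter improving~\cite{GPSW26}. An online bound for balanced reference trees, with an additive term of $\OO(m\log k\log\log n)$, appears in~\cite{CGJPY24}.

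We prove that the cost of splaying, and that of Greedy, is at most
\begin{equation}\label{E:main}
2^{\OO(c)}\bigl(m\log(k+1)+(m+D+n)\,\alpha_c(n)\bigr)
\end{equation}
for every $k$-finger strategy and every integer $c\geq 3$. Here $\alpha_c$ is level $c$ of the inverse Ackermann hierarchy, so that $\alpha_3=\log^*$. Taking $c=4$ shows that both algorithms have the $k$-finger property for all $k\geq\log^* n$, and each larger constant $c$ lowers this threshold. As far as we know, no online binary search tree was known to achieve the optimal slowdown throughout this range. We do not settle the question for constant $k$. In that case the best choice of $c$ leaves an extra factor of $2^{\OO(\alpha(n))}$, where $\alpha$ is the inverse Ackermann function.

Our starting point is the analysis of pure pairing heaps by Tarjan and Xu~\cite{TX26}. They divide each list of siblings into \emph{node groups}, which the algorithm knows nothing about. A group grows for a time and afterward can only shrink, so they can study each group by itself and then count the groups. The same idea underlies the competitive ratio of~\cite{Splay26}. We use many overlapping systems of groups, whose growth is governed by the motion of the fingers. We charge a group only when it has almost disappeared, so each group costs a bounded amount, however large it once was. Most of the work lies in choosing so few groups that we can afford them all, yet so many that long stretches of a search path consume nearly empty ones.

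We borrow two other tools. One is the distinction between hidden and visible keys, used for Greedy in~\cite{CGKMS15,GPSW26}. The other is a theorem of Alon et al.~\cite{AKNSS08} on stabbing chains of intervals, which is the only earlier result that our proof of~\eqref{E:main} assumes. Inverse Ackermann bounds for splaying were obtained earlier, for deque sequences, by Sundar~\cite{Sundar92} and Pettie~\cite{Pettie08}.

Nine sections follow. Section~\ref{S:model} describes splaying and puts the finger strategy into a convenient form. Section~\ref{S:visible} introduces our terminology. Section~\ref{S:groups} defines node groups and bounds the charge to each. Sections~\ref{S:labels} and~\ref{S:tuples} develop the two devices from which we build groups, \emph{labels} and \emph{depth tuples}. Section~\ref{S:short} counts the nodes touched inside subtrees that hold no finger. Section~\ref{S:long} counts the touched subtrees themselves and completes the analysis of splaying. Section~\ref{S:greedy} treats Greedy, and Section~\ref{S:remarks} discusses what remains open.

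\section{Splaying and fingers}\label{S:model}

We identify the nodes of the splay tree with their keys, and we assume $n\geq2$. An access to $x$ \emph{touches} the nodes on the path from the root to $x$, including $x$. Its \emph{cost} is the number of nodes it touches. It then moves $x$ to the root by \emph{splay steps}. Let $y$ be the parent of $x$ and $z$ its grandparent.

\begin{itemize}
\item[] \emph{Zig}: If $y$ is the root, rotate $x$ over $y$.
\item[] \emph{Zig-zag}: If $x$ is between $y$ and $z$ in key order, rotate $x$ over $y$ and then over $z$.
\item[] \emph{Zig-zig}: Otherwise, rotate $y$ over $z$ and then $x$ over $y$. By analogy with a link in a pairing heap, we call $z$ the \emph{loser} of the step.
\end{itemize}

The steps take the proper ancestors of $x$ in consecutive pairs, from the bottom up.

The \emph{left guard} of a node $v$ is its largest ancestor smaller than $v$, or $0$ if there is none. The \emph{right guard} is its smallest ancestor larger than $v$, or $n+1$ if there is none. The subtree of $v$ consists of the keys strictly between its guards. Thus an access to $x$ touches $v$ exactly when $x$ is strictly between the guards of $v$.

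Let $a_1<\dots<a_j$ be the touched nodes smaller than $x$, and let $a_0=0$. If $a_i$ is a loser, it ends as the left child of $a_{i+1}$, which is not a loser. The other $a_i$ end on a path that starts at the left child of $x$ and follows right children. Hence after the access:
\begin{equation}\label{E:guards}
\begin{array}{l}
\text{a loser $a_i$ has guards $a_{i-1}$ and $a_{i+1}$;}\\
\text{any other $a_i$ has left guard $a_{i-1}$ or $a_{i-2}$, and right guard $x$.}
\end{array}
\end{equation}
The touched nodes larger than $x$ behave symmetrically.

Fix a $k$-finger strategy in which the fingers traverse $D$ edges. We discard unused fingers, so that $k\leq m$. We replace each node of the reference tree by a leaf holding its key and at most two internal nodes. This gives a full binary tree $R$ whose leaves are $1,\dots,n$ in order, and it turns a distance $d$ into a distance of at most $2d+4$. The fingers move in $R$ by \emph{steps}, one edge at a time. At the start and at each access all fingers are on leaves, and at an access to $x$ one is on leaf $x$. Let $M$ be $n$ plus the number of steps. Then $M=\OO(m+D+n)$.

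To avoid confusion with the splay tree, we call the nodes of $R$ \emph{ranges}, and we identify each with the interval of keys at the leaves below it. There are fewer than $2n$ ranges, and their depths lie in $\{0,\dots,n-1\}$. A range is \emph{occupied} if its subtree in $R$ holds a finger.

\section{Visible nodes and victims}\label{S:visible}

Let $J$ be an interval of keys, and consider an access to $x$. We need the following terms.

\begin{itemize}
\item[] A node of $J$ is \emph{hidden in $J$} if both its guards are in $J$, and \emph{visible in $J$} otherwise. A node visible in $J$ is visible in every subinterval that contains it.

\item[] The \emph{top} of $J$ is its shallowest node in the splay tree. It is an ancestor of every node of $J$.

\item[] The \emph{rim} of $J$ consists of $x$, if $x\in J$, and on each side of $x$ the two touched nodes of $J$ farthest from $x$, or all of them if there are fewer than two.

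\item[] The \emph{columns} of the access are the maximal unoccupied ranges and the occupied leaves. They partition the keys. A column is \emph{touched} if it contains a touched node.

\item[] On each side of $x$ we cut the sorted list of touched nodes into \emph{blocks} of six consecutive nodes, with at most five nodes left over.
\end{itemize}

Let $B$ be the number of blocks and $T$ the number of touched columns, each summed over all accesses. The total cost is at most $6B+11m$. We shall bound $B$ in terms of $T$, and then $T$ in terms of a small multiple of $B$.

\begin{lemma}\label{L:visible}
For any access to $x$ and any interval $J$:
(i) A node that is not touched keeps its guards.
(ii) If $x\notin J$, every touched node of $J$ is visible in $J$ before the access, so no hidden node of $J$ becomes visible.
(iii) An untouched node between two touched nodes of $J$ is hidden in $J$.
(iv) If $x\in J$, every touched node visible in $J$ after the access is in the rim of $J$.
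(v) A node in the rim of $J$ is in the rim of every subinterval that contains it. Every rim has at most five nodes, and the rim of a column has at most two.
\end{lemma}
\begin{proof}
The subtree of an untouched node does not change, which gives (i). If $x\notin J$ is between the guards of a node of $J$, one guard is outside $J$, which gives (ii). The keys between two consecutive touched nodes form a subtree hanging from the search path, which gives (iii). Part (iv) follows from~\eqref{E:guards}. Part (v) follows from the definition, since the column containing $x$ is the leaf $x$.
\end{proof}

Zig-zag steps hide nothing, so a block need not contain a loser. The next lemma shows that the loss is only postponed.

\begin{lemma}\label{L:victim}
Among the middle four nodes of each block is a node $v$ with the following property. For every interval $J$ containing the block, either $v$ is hidden in $J$ after the access, or the next access that touches $v$, if there is one, is to a key of $J$ or leaves $v$ hidden in $J$.
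\end{lemma}
\begin{proof}
By symmetry let the block be $u_0<\dots<u_5<x$. If one of $u_1,\dots,u_4$ is a loser, it has the property by~\eqref{E:guards}. Otherwise, after the access $u_{i+1}$ is the right child of $u_i$ for $i=1,2,3$, and $u_2$ has left guard $u_1$.

If $u_2$ is never touched again, choose $v=u_2$. Otherwise let the next access that touches $u_2$ be to $y$. Until then the subtree of $u_2$ is untouched, so $y>u_1$. If $y\leq u_4$, again choose $v=u_2$. If $y>u_4$, then $u_2,u_3,u_4$ are consecutive on the path to $y$, and all are smaller than $y$. A zig-zig step pairs $u_3$ with $u_2$ or with $u_4$. Its loser ends with guards $u_1,u_3$ or $u_2,u_4$. Choose this loser as $v$.
\end{proof}

We fix one such node in each block and call it the \emph{victim} of the block.

\section{Node groups}\label{S:groups}

A \emph{group} of an interval $J$ is a set of nodes that exists during some period of time and obeys three rules:

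\begin{itemize}
\item[] Rule 1: Its nodes are visible in $J$. A node that becomes hidden in $J$ leaves the group.
\item[] Rule 2: A node touched by an access to a key of $J$ leaves the group.
\item[] Rule 3: No node joins the group after the group is formed.
\end{itemize}

Nodes may also leave for other reasons. Our groups thus correspond to the shrinking groups of~\cite{TX26}, except that a node can be in many groups at once.

A \emph{window} is a set of consecutive blocks of one access, all on the same side of the accessed key. If $u<v<u'$ are victims of a window, the block of $v$ lies between $u$ and $u'$. A window \emph{hits} a group $G$ of $J$ if two conditions hold just before the access: $G$ contains the victim of a block of the window that lies in $J$, and $G$ has no more nodes than the window has.

\begin{lemma}\label{L:hits}
Consider a family of windows, each of $w$ blocks, no two of which share a block. At most $12w$ of them hit any given group.
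\end{lemma}
\begin{proof}
When the group is first hit, it has at most $6w$ nodes. By Rule 3, every hit uses one of these as its victim. A node used by one access is gone after the next access that touches it, by Lemma~\ref{L:victim} and Rules 1 and 2. Hence each node is used at most twice.
\end{proof}

A window \emph{encloses} a group $G$ of $J$ if it has a node in $J$ smaller than all nodes of $G$ and a node in $J$ larger than all nodes of $G$. We usually verify the size condition of a hit by means of the following lemma.

\begin{lemma}\label{L:enclose}
A window contains every node of a group that it encloses.
\end{lemma}
\begin{proof}
Each node of the group is visible in $J$ and lies between two touched nodes of $J$. By Lemma~\ref{L:visible}(iii) it is touched. The nodes of a window are consecutive among the touched nodes.
\end{proof}

\section{Visits and labels}\label{S:labels}

Our first system of groups follows the fingers. A \emph{visit} to a range is a maximal period during which it is occupied. We also give every range a fictitious \emph{initial visit}. The initial visits are simultaneous and end before anything else happens. Each visit to a range is contained in a unique visit to each of its ancestors. Each step begins at most one visit, so there are $\OO(M)$ visits.

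A node visible in a range $J$ has a \emph{label in $J$}, which is a visit to $J$. At first every label is the initial visit. After each access, for each occupied range $J$, we \emph{relabel} with the current visit to $J$ every node of the rim of $J$ that is visible in $J$. No other label changes.

By Lemma~\ref{L:visible}(i), (ii), and (iv), a node that becomes visible in $J$ is relabeled, so labels are always defined. By (iv), a node touched by an access to a key of $J$ is either hidden or relabeled. It follows that once a visit to $J$ has ended, the nodes bearing that label form a group of $J$. So do those among them that lie in any fixed interval.

\begin{lemma}\label{L:consecutive}
At the end of a visit $w$ to $J$, the nodes labeled $w$ are consecutive among the nodes visible in $J$.
\end{lemma}
\begin{proof}
The claim is trivial for the initial visit and for a visit during which no node of $J$ is touched. Otherwise we maintain an interval $H\subseteq J$ such that a visible node has label $w$ if and only if it is in $H$. The interval is empty until a node of $J$ is touched, and from then on it contains the top of $J$. Consider an access to $x$ that touches a node of $J$, and hence touches the top.

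Suppose $x\in J$. Let $H'$ be the smallest interval containing the touched nodes of $J$. By Lemma~\ref{L:visible}(iii) and (iv), every node of $H'$ visible after the access is relabeled. The new top is $x$.

Suppose $x\notin J$. The old top is the touched node of $J$ farthest from $x$, and the new top is this node or the next touched node. Both are in the rim. Let $H'$ be the smallest interval containing the rim. By Lemma~\ref{L:visible}(iii), again every node of $H'$ visible after the access is relabeled.

In both cases $H'$ contains the old top and the new top, and no node outside $H'$ is relabeled or becomes visible. We replace $H$ by the interval $H\cup H'$.
\end{proof}

\begin{lemma}\label{L:runs}
There is a family of $\OO(M)$ groups, called \emph{runs}, with the following property. Whenever a range $J$ is unoccupied, its visible nodes are partitioned into runs of $J$, each consisting of consecutive visible nodes with the same label.
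\end{lemma}
\begin{proof}
At the end of each visit $w$ to $J$, make the nodes labeled $w$ into a run. The other visible nodes are survivors of older runs. By Lemma~\ref{L:consecutive}, the survivors of each older run are still consecutive, except that one older run may have survivors on both sides of the new run. Replace that run by two new ones. This forms at most three runs per visit.
\end{proof}

We also need to compare the labels of one node in different ranges. A node $v$ has a \emph{break above $J$} if it is visible in both $J$ and the parent of $J$, and its label in $J$ is not contained in its label in the parent. If a break disappears and later reappears, we count it as a new break.

\begin{lemma}\label{L:breaks}
(i) There are at most $4T$ breaks. (ii) There are at most $8T$ blocks whose victim, just before the access, has a break above a range containing the block.
\end{lemma}
\begin{proof}
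There are no breaks initially. An access relabels $v$ in the ranges that are occupied, that have $v$ in their rim, and in which $v$ ends up visible. On the path from the root of $R$ to leaf $v$, the first condition holds on a prefix, and each of the other two holds on a suffix. Hence $v$ is relabeled on a subpath. The new labels are current visits, so they are nested, and new breaks can appear only at the two ends of the subpath. A relabeled node is in the rim of its column, by Lemma~\ref{L:visible}(v), so there are at most two per touched column. This proves (i).

Suppose victim $v$ has a break above a range $J$ containing its block. By Lemma~\ref{L:victim}, by the end of the next access that touches $v$, either $v$ has become hidden in $J$, or it has been touched by an access to a key of $J$. The first event ends the break. So does the second, because afterward $v$ is either hidden in the parent of $J$ or labeled in both ranges with their current visits. Thus each break accounts for at most two blocks, which proves (ii).
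\end{proof}

\section{Depth tuples}\label{S:tuples}

Our remaining groups are attached to vertical paths in $R$. We cannot afford a group for every such path, so we use only paths whose depths belong to a sparse family.

Let $\alpha_1(n)=\lceil n/2\rceil$. For $c\geq2$ let $\alpha_c(n)=0$ if $n\leq1$, and $\alpha_c(n)=1+\alpha_c(\alpha_{c-1}(n))$ otherwise. Thus $\alpha_2(n)=\lceil\log_2 n\rceil$ and $\alpha_3(n)=\log^*n$. Let $\alpha(n)$ be the least $c$ with $\alpha_c(n)\leq3$.

An \emph{interval chain of length $\ell$} is a sequence of $\ell$ nonempty intervals of integers, each beginning just after the previous one ends. An increasing tuple of integers \emph{stabs} the chain if its entries lie in distinct intervals of the chain.

\begin{theorem}[Alon, Kaplan, Nivasch, Sharir, and Smorodinsky~\cite{AKNSS08}]\label{T:chains}
For each $c\geq3$ there are $p=2c$ and $q=2^{\OO(c)}$ such that the following holds for all $N$. Some set of $\OO(N\alpha_c(N))$ triples stabs every interval chain of length $p$ in $\{1,\dots,N\}$, and some set of $\OO(N\alpha_c(N))$ quadruples stabs every such chain of length $q$. The implied constants are absolute.
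\end{theorem}

We fix $c$, $p$, and $q$ from now on. The \emph{weight} $\omega(\delta)$ of a depth $\delta$ is the number of ranges of depth $\delta$ plus the number of steps along edges whose lower end has depth $\delta$. The weights sum to at most $2M$. The weight of a tuple of depths is the sum of the weights of its entries.

A tuple $\delta_1<\dots<\delta_j$ \emph{fits} a sequence $e_0<\dots<e_\ell$ if $e_0<\delta_1$, $\delta_j\leq e_\ell$, and each interval $[\delta_i,\delta_{i+1})$ contains a term of the sequence.

\begin{lemma}\label{L:tuples}
There is a set of triples and quadruples of depths, of total weight $\OO(M\alpha_c(n))$, such that one of the triples fits each increasing sequence of $p+1$ depths, and one of the quadruples fits each increasing sequence of $q+1$ depths.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{T:chains} with $N=2n$. For a shift $s\in\{1,\dots,n\}$, subtract $s$ from all entries, and discard the tuples that leave $\{0,\dots,n-1\}$. Given a sequence of depths, the intervals $(e_{i-1}+s,e_i+s]$ form a chain. A tuple that stabs this chain fits the sequence after it is shifted. A given entry of a given tuple is shifted to each depth by at most one $s$. Hence the average over $s$ of the total weight is $\OO(n\alpha_c(2n))\cdot 2M/n=\OO(M\alpha_c(n))$. Some shift does at least as well as the average.
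\end{proof}

We call the tuples given by Lemma~\ref{L:tuples} \emph{chosen}.

\section{Short windows}\label{S:short}

In this section we bound the number of blocks in terms of the number of touched columns. We use the runs together with one more system of groups.

Take a chosen triple $(\delta_1,\delta_2,\delta_3)$, a range $J_3$ of depth $\delta_3$, a visit $w$ to $J_3$, and a side, left or right. Let $J_1$ and $J_2$ be the ancestors of $J_3$ at depths $\delta_1$ and $\delta_2$, and let $w'$ be the visit to $J_1$ containing $w$. When $w'$ ends, we form a \emph{triple group} of $J_1$. It consists of the nodes of $J_2\setminus J_3$ that lie on the given side of $J_3$ and have label $w'$ in $J_1$. There are at most $2\omega(\delta_3)$ visits to ranges of depth $\delta_3$, so there are $\OO(M\alpha_c(n))$ triple groups.

Let $r=2p+2$ and $C=2\cdot4^{r+1}$. For each access and each column, we cut the blocks that lie entirely in the column into \emph{short windows} of $C$ blocks, with fewer than $C$ blocks left over. A column containing a block is unoccupied. Hence each victim of a short window is visible, and has a label, in every range of the column that contains it. All labels in the next lemma are those just before the access.

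\begin{lemma}\label{L:short}
Suppose no victim of a short window has a break above a range containing its block. Then the window hits a run or a triple group.
\end{lemma}
\begin{proof}
Let $K_0$ be the column containing the window, and let $J\subseteq K_0$ be a range. If the victims whose blocks lie in $J$ belong to three different runs of $J$, the window encloses the middle run, and hence hits it by Lemma~\ref{L:enclose}. We may therefore assume:
\begin{equation}\label{E:two}
\text{the victims whose blocks lie in a range $J\subseteq K_0$ have at most two labels in $J$.}
\end{equation}

We construct ranges $K_0\supset K_1\supset\dots\supset K_r$ and sets of victims $S_0\supset S_1\supset\dots\supset S_r$. The victims in $S_i$ will have their blocks in $K_i$ and a common label $w_i$ in $K_i$. By~\eqref{E:two} we can start with $|S_0|\geq C/2$.

Suppose $|S_i|\geq2$. Each child of the smallest range containing $S_i$ contains part of $S_i$. Let $K_{i+1}$ be a child containing at least half, and let $u_i$ be a victim of $S_i$ in the other child. Every victim in $S_i\cap K_{i+1}$, except perhaps the smallest and the largest, has its block in $K_{i+1}$. By~\eqref{E:two}, at least half of these have a common label in $K_{i+1}$. They form $S_{i+1}$. Then $|S_{i+1}|\geq|S_i|/4-1$, so $|S_{i+1}|+2\geq(|S_i|+2)/4$. By the choice of $C$ we have $|S_i|\geq2$ for all $i\leq r$, and the construction succeeds.

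For each range $J$ on the path from $K_0$ to $K_r$, let $w(J)$ be the visit to $J$ containing $w_r$. A victim in $S_r$ has no break on this path, so $w_i=w(K_i)$ for every $i$. Victim $u_i$ has no break above $K_i$ or above any of its ancestors. Therefore:
\begin{equation}\label{E:label}
\text{$u_i$ has label $w(J)$ in every range $J$ on the path from $K_0$ to $K_i$.}
\end{equation}

Let $d_i$ be the depth of the parent of $K_{i+1}$. The $d_i$ increase strictly, and a range on the path contains $u_i$ exactly when its depth is at most $d_i$. At least $p+1$ of the $u_i$ lie on the same side of $K_r$, say the left. Take a chosen triple $(\delta_1,\delta_2,\delta_3)$ that fits the depths $d_i$ of $p+1$ of them, and let $J_1,J_2,J_3$ be the ranges on the path at depths $\delta_1,\delta_2,\delta_3$. Because the triple fits, there are $a<b$ such that $u_a\in J_1\setminus J_2$ and $u_b\in J_2\setminus J_3$, both on the left.

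Let $G$ be the triple group determined by this triple, the visit $w(J_3)$, and the left side. It has already been formed, since $J_1$ is unoccupied. We have $K_b\subseteq K_{a+1}\subseteq J_1$. Thus the block of $u_b$ lies in $J_1$, and $u_b\in G$ by~\eqref{E:label}. Victim $u_a$ is to the left of $G$, the victims in $S_r$ are to its right, and all are in $J_1$. The window encloses $G$, and hence hits it.
\end{proof}

\begin{theorem}\label{T:blocks}
$B\leq 9CT+\OO(C^2M\alpha_c(n))$.
\end{theorem}
\begin{proof}
At most $T$ blocks meet more than one column, and at most $(C-1)T$ others are in no short window. By Lemma~\ref{L:breaks}(ii), at most $8T$ short windows fail the hypothesis of Lemma~\ref{L:short}. Each of the others hits one of $\OO(M\alpha_c(n))$ groups, and by Lemma~\ref{L:hits} each group is hit at most $12C$ times. Each short window has $C$ blocks.
\end{proof}

\section{Long windows}\label{S:long}

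It remains to count the touched columns. Let $Q=2q+2$ and $L=162CQ$. For each access, we cut the blocks on each side of the accessed key into \emph{long windows} of $L$ blocks, with fewer than $L$ left over. A long window is \emph{wide} if its victims lie in at least $Q$ columns.

To count wide windows we divide the access sequence into at most $2m/k$ \emph{epochs} of at most $k$ accesses. A leaf is \emph{active} in an epoch if it holds a finger when the epoch begins or is accessed during the epoch. There are at most $2k$ active leaves. Consider the subtree of $R$ formed by these leaves and their ancestors. Its ranges with exactly one child in the subtree form fewer than $4k$ maximal vertical paths, which we call \emph{stems}. An \emph{atom} is an active leaf, or the union of the subtrees hanging from one side of a stem if this union is nonempty. The atoms partition the keys into at most $10k$ intervals.

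\begin{lemma}\label{L:three-atoms}
The number of long windows whose victims lie in three or more atoms is $\OO(Lm\log(k+1))$.
\end{lemma}
\begin{proof}
For each epoch, build a balanced binary tree whose leaves are the atoms in order. Call the interval of keys below a node of this tree a \emph{zone}. When the epoch begins, for each zone $J$ and each atom in $J$, form a group of $J$ from the nodes of the atom that are visible in $J$. After each access, for each zone $J$ containing the accessed key, form a group of $J$ from the touched nodes visible in $J$. Such a group has at most five nodes. Nodes leave these groups only as Rules 1 and 2 require. By Lemma~\ref{L:visible}, throughout the epoch each node visible in a zone is in one of its groups. There are $\OO(k\log(k+1))$ groups per epoch.

Consider an access to $x$. Since $x$ is an atom, the other keys are covered by $\OO(\log(k+1))$ disjoint zones. Hence all but $\OO(\log(k+1))$ long windows of the access lie in a zone $J$ that does not contain $x$. Suppose such a window has victims $u<v<u'$ in different atoms. Then $v$ is visible in $J$. Its group either has at most five nodes, or lies in the atom of $v$ and is enclosed by the window. In both cases the window hits the group. Lemma~\ref{L:hits} completes the proof.
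\end{proof}

\begin{lemma}\label{L:two-atoms}
The number of wide windows whose victims lie in at most two atoms is $\OO(LM\alpha_c(n))$.
\end{lemma}
\begin{proof}
Take a chosen quadruple $(\delta_1,\dots,\delta_4)$ and nested ranges $J_1\supset\dots\supset J_4$ of these depths. A \emph{quiet period} is a maximal period during which $J_4$ is occupied and every finger in the subtree of $J_1$ is in the subtree of $J_4$. For each quiet period and each side, let $J$ be the part of $J_1\setminus J_4$ on that side of $J_4$. No key of $J$ is accessed during the period. By Lemma~\ref{L:visible}(ii), the nodes of $J\cap(J_2\setminus J_3)$ that are visible in $J$ form a group of $J$ during the period. We call it a \emph{quadruple group}.

A quiet period begins at the start, or with a step down into $J_4$, or with a step up out of $J_1$. In the last case the step and the quadruple determine $J_4$, since $J_4$ is occupied and holds every finger remaining below $J_1$. Hence a quadruple has at most $\omega(\delta_1)+\omega(\delta_4)$ quiet periods, over all choices of ranges. By Lemma~\ref{L:tuples} there are $\OO(M\alpha_c(n))$ quadruple groups. By Lemma~\ref{L:hits} it suffices to show that each window in question hits one.

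Such a window has victims in $q+1$ different columns within one atom. This atom hangs from a stem. At the time of the access every finger is on an active leaf, so either all ranges of the stem are occupied or none is. If none were, the atom would lie in one column. Thus all are occupied, and the columns in the atom are the subtrees hanging from the stem.

The $q+1$ victims therefore hang from ranges of distinct depths. Take a chosen quadruple that fits these depths, and let $J_1,\dots,J_4$ be the corresponding ranges of the stem. The access is in one of their quiet periods. For $i=1,2,3$ the atom has a victim $v_i$ of the window in $J_i\setminus J_{i+1}$. Let $G$ be the quadruple group on the side of the atom, and let $J$ be its interval. Then $v_2\in G$ by Lemma~\ref{L:visible}(ii). Both $G$ and the block of $v_2$ lie between $v_1$ and $v_3$, which are in $J$. The window encloses $G$, and hence hits it.
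\end{proof}

\begin{theorem}\label{T:columns}
$T\leq 9QB/L+\OO\bigl(L^2(m\log(k+1)+M\alpha_c(n))\bigr)$.
\end{theorem}
\begin{proof}
Each access touches at most $12L$ nodes that are in no long window. Each wide window meets at most $6L$ columns, and Lemmas~\ref{L:three-atoms} and~\ref{L:two-atoms} bound the number of wide windows. In any window, at most eight nodes lie between two consecutive victims, and at most four lie beyond the victims at each end. Nodes between two victims in the same column are in that column. Hence a long window that is not wide meets at most $9Q$ columns. There are at most $B/L$ long windows.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{T:main}
Suppose a $k$-finger strategy serves a sequence of $m$ accesses to $n$ keys by traversing $D$ edges. For every $c\geq3$, the cost of splaying the sequence from any initial tree is at most
\[2^{\OO(c)}\bigl(m\log(k+1)+(m+D+n)\,\alpha_c(n)\bigr).\]
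\end{theorem}
\begin{proof}
Substitute Theorem~\ref{T:columns} into Theorem~\ref{T:blocks}. Since $81CQ/L=1/2$, we obtain
\[B\leq B/2+\OO\bigl(CL^2(m\log(k+1)+M\alpha_c(n))\bigr).\]
Both $C$ and $L$ are $2^{\OO(c)}$, we have $M=\OO(m+D+n)$, and the cost is at most $6B+11m$.
\end{proof}

\begin{corollary}\label{C:main}
(i) For each fixed $c\geq2$, the cost of splaying $X$ is $\OO((F_k(X)+n)\log(k+1))$ for all $k\geq\alpha_c(n)$. In particular this holds for all $k\geq\log^*n$. (ii) For all $k\geq1$, the cost is at most $2^{\OO(\alpha(n))}(m\log(k+1)+F_k(X)+n)$.
\end{corollary}
\begin{proof}
If $k\geq\alpha_c(n)$, then $\alpha_{c+1}(n)\leq1+\alpha_{c+1}(k)\leq 1+\lceil\log_2k\rceil$. Theorem~\ref{T:main} with $c+1$ in place of $c$ gives (i). The theorem with $c=\max\{3,\alpha(n)\}$ gives (ii).
\end{proof}

\section{Greedy}\label{S:greedy}

We use the geometric form of Greedy, which an online binary search tree can simulate with constant slowdown~\cite{DHIKP09}. Each key has a \emph{stamp}. The initial stamps are arbitrary non-positive numbers, which can encode an initial tree. Access number $t$, to key $x$, touches $x$ and every key $v$ whose stamp exceeds all other stamps in the closed interval between $x$ and $v$. The touched keys get stamp $t$, and their number is the cost.

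\begin{theorem}\label{T:greedy}
Theorem~\ref{T:main} and Corollary~\ref{C:main} also hold for Greedy.
\end{theorem}
\begin{proof}
The details of splaying enter our analysis only through Lemmas~\ref{L:visible},~\ref{L:victim}, and~\ref{L:consecutive}, so we verify these. Let the guards of $v$ be the nearest keys on each side whose stamps are at least that of $v$, with $0$ and $n+1$ as defaults. As before, an access to $x$ touches $v$ exactly when $x$ is strictly between its guards. Let the rim of $J$ consist of the smallest and the largest touched key of $J$.

If $v$ is not touched, its guard on the side of $x$ prevents every key strictly between its guards from being touched. This gives Lemma~\ref{L:visible}(i). The proof of (ii) is unchanged. After the access the touched keys have the largest stamp, so every key strictly between two touched keys of $J$ is hidden in $J$. With (i), this gives (iii) and (iv). It also gives Lemma~\ref{L:victim}, with any middle node as the victim. Part (v) is immediate.

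For Lemma~\ref{L:consecutive}, call every key of largest stamp in $J$ a top, and require $H$, once it is nonempty, to contain all the tops. An access that touches a key of $J$ touches a top nearest to $x$. Let $H'$ be the smallest interval containing the touched keys of $J$. It contains an old top and all the new tops, and the keys in it that remain visible are in the rim. Hence we can again replace $H$ by the interval $H\cup H'$.
\end{proof}

\section{Remarks}\label{S:remarks}

Neither algorithm depends on $k$, the reference tree, or the strategy, so our bounds hold for all of them at once. In~\eqref{E:main} the factor $\log(k+1)$ multiplies the number of accesses and not the distance traveled. When the fingers make long moves and $k$ is not tiny, the bound therefore also improves on the cost of the offline simulation in~\cite{CGKMS18}.

For a constant number of fingers a factor of $2^{\OO(\alpha(n))}$ remains. It comes entirely from Theorem~\ref{T:chains}. Alon et al.\ also proved that chains of a fixed length cannot be stabbed by linearly many triples, so a better choice of tuples will not remove it. Whether splay trees and Greedy have the $k$-finger property for constant $k\geq2$ remains open.

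\end{document}
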